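\documentclass[reqno,11pt]{amsart}
\usepackage[top=2.0cm,bottom=2.0cm,left=3cm,right=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Weak solutions of the pressureless Navier--Stokes system]
{Global weak solutions and concentration of mass for the compressible pressureless Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compressible pressureless Navier--Stokes system in $\R^d$ with large data, and ask whether the existence theorem of Lions and Feireisl survives the removal of the pressure. For every $d\geq3$ and all admissible viscosities, it does not. We exhibit smooth compactly supported velocities of arbitrarily small energy that crush a whole ball of an initially homogeneous gas to a point, exactly at the first singular time. A weak--strong uniqueness principle then shows that these data admit no global renormalized finite energy weak solution whose density remains a function. On the other hand, for $d\geq2$ and arbitrary data of finite energy, we construct a global solution made of a renormalized fluid and a measure, which we call the condensate. The condensate carries every defect in the equations, and it vanishes as long as the fluid density is locally square integrable. The construction rests on an effective viscous flux identity that requires no uniform integrability of the density.
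\end{abstract}

\maketitle

\section{Introduction}
\subsection{The system and some related results}
We consider the Cauchy problem in $\R^d$, $d\geq2$, for the compressible pressureless Navier--Stokes system
\begin{equation}\label{PNS}
\left\{
\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)=\mathcal Lu:=\mu\Delta u+(\mu+\nu)\nabla\dv u,\\
&(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{aligned}\right.
\end{equation}
Here $\rho\geq0$ is the density, $u$ is the velocity, and $(\rho,u)$ tends to $(1,0)$ at infinity. The viscosities are constants with
\[
\mu>0,\qquad \lambda:=2\mu+\nu>0.
\]
The system models viscous dust and collective motion \cite{DMT}. It is also the formal high Mach number limit of the isentropic Navier--Stokes equations.

With a pressure $\rho^\gamma$, all finite energy data generate global renormalized weak solutions, provided that $\gamma$ is not too small. This is the theorem of Lions \cite{Lions}. In three dimensions it was extended to $\gamma>3/2$ by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}, and a recent preprint of Liu and Zhang \cite{LZ} reaches $\gamma>9/8$. Smooth solutions may implode, as shown by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, but the potential energy keeps the density bounded in $L^\gamma_{\rm loc}$.

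For \eqref{PNS}, large solutions are global in one dimension, see Boudin \cite{Boudin}. In higher dimensions, global solutions were constructed by Danchin, Mucha and Tolksdorf \cite{DMT} for densities close to a constant, and by Danchin \cite{Danchin} and Wang, Wu and Xu \cite{WWX} for large density variations. Li, Ni and Zhang \cite{LNZ} studied global existence and decay in the critical space $\dot B^{d/2}_{2,1}\times\dot B^{d/2-1}_{2,1}$, and Xu and Zhong \cite{XZ} allowed vacuum. All these multidimensional results require a small scaling invariant quantity or a large bulk viscosity.

For general data, the existence of weak solutions has remained open. As stressed in \cite{DMT,Danchin,LNZ}, the compactness method of Lions and Feireisl is not available, and the difficulty is usually attributed to the absence of an effective viscous flux. The lack of compactness of the density is also singled out in \cite{LNZ} as an obstacle to the high Mach number limit. Without viscosity, mass does concentrate on hypersurfaces and at points; see \cite{ERS} and, for radial flows, \cite{NNOS,CHT}. In one dimension viscosity prevents this, and one could hope that it does so in general.

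We show that for $d\geq3$ it does not, and that the analogue of the Lions--Feireisl theorem is false. We also show that the effective flux identity remains true for \eqref{PNS}. It yields global solutions for arbitrary data, once the concentrated mass is accounted for.

\subsection{Notations and basic facts}
We write $B_r$ for the ball of radius $r$ centered at the origin, $H^\infty=\bigcap_sH^s(\R^d)$, and $\dot f=\partial_tf+u\cdot\nabla f$. The function $J_\epsilon$ is a standard radially nonincreasing mollifier in $x$. With $\kappa=\min\{\mu,\lambda\}$, define on $d\times d$ matrices
\begin{equation}\label{defA}
AM:=\mu M+(\kappa-\mu)M^\top+(\lambda-\kappa)(\tr M)\,{\rm Id}.
\end{equation}
Then $\mathcal Lu=\dv(A\nabla u)$. Splitting $M$ into its symmetric and antisymmetric parts gives $AM:M\geq\kappa|M|^2$.

A \emph{regular solution} is one for which $(\rho-1,u)$ is $C^1$ in time with values in $H^\infty$ and $\rho>0$. \emph{Finite energy data} are measurable pairs with
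\begin{equation}\label{data}
\rho_0\geq0,\qquad \sqrt{\rho_0}-1\in L^2,\qquad \sqrt{\rho_0}\,u_0\in L^2.
\end{equation}
Let $\mathcal B$ be the set of smooth functions on $[0,\infty)$ that are constant for large arguments.

\begin{defn}\label{D1}
A \emph{weak solution with condensate} on $[0,T]$ is a collection $(\rho,u,\rho^c,u^c,\Theta)$ with the following properties.

(i) $\rho\geq0$, $\sqrt\rho-1\in L^\infty(0,T;L^2)$ and $u\in L^2(0,T;H^1)$. The condensate $\rho^c(t)$ is a weakly measurable family of nonnegative measures with essentially bounded total mass. Its velocity $u^c$ is a Borel vector field, and $\Theta$ is a Borel field of nonnegative symmetric matrices.

(ii) In the sense of distributions, with initial values $\rho_0$ and $\rho_0u_0$,
\begin{equation}\label{weak}
\left\{
\begin{aligned}
&\partial_t(\rho+\rho^c)+\dv(\rho u+\rho^cu^c)=0,\\
&\partial_t(\rho u+\rho^cu^c)+\dv\big(\rho u\otimes u+\rho^c(u^c\otimes u^c+\Theta)\big)=\mathcal Lu.
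\end{aligned}\right.
\end{equation}

(iii) For every $\beta\in\mathcal B$, with initial value $\beta(\rho_0)$,
\begin{equation}\label{ren}
\partial_t\beta(\rho)+\dv(\beta(\rho)u)+\big(\rho\beta'(\rho)-\beta(\rho)\big)\dv u=0.
\end{equation}

(iv) For almost every $t$,
\begin{equation}\label{energy}
\int\rho|u|^2\dd x+\int\big(|u^c|^2+\tr\Theta\big)\dd\rho^c+2\int_0^t\!\!\int A\nabla u:\nabla u\dd x\dd s\leq\int\rho_0|u_0|^2\dd x.
\end{equation}
\end{defn}

By \eqref{weak}, the total density $\rho+\rho^c$ has a representative $\mathfrak M(t)$ that is vaguely continuous on $[0,T]$ with values in Radon measures.

\begin{defn}\label{D2}
A \emph{Lions--Feireisl solution} on $[0,T]$ is a solution as above for which $\rho^c=0$ and $\mathfrak M(t)\in L^1_{\rm loc}$ for every $t\in[0,T]$.
\end{defn}

This is the usual notion of renormalized finite energy weak solution, except that the density is only required to be a function at each time. The requirement is met if $\rho\in C([0,T];L^1_{\rm loc})$, or if $\rho\in L^\infty(0,T;L^q_{\rm loc})$ for some $q>1$.

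\subsection{Main results}
Our first result needs no smallness, symmetry or lower bound on the density.

\begin{thm}[Global existence]\label{T1}
Let $d\geq2$. For all data satisfying \eqref{data}, problem \eqref{PNS} has a weak solution with condensate defined for all $t\geq0$.

Moreover, any weak solution with condensate such that $\rho\in L^2_{\rm loc}([0,T]\times\R^d)$ has $\rho^c=0$ on $(0,T)$. In that case $(\rho,u)$ solves \eqref{PNS} in the sense of distributions.
\end{thm}

\begin{rem}
Definition \ref{D1} is related to the dissipative measure-valued solutions of \cite{FGSW}, but it is more rigid. Equation \eqref{ren} holds without defect, and the defects in \eqref{weak} are absolutely continuous with respect to the condensed mass. The definition does not provide a closed evolution law for the condensate.
\end{rem}

The next theorem shows that the definition determines the solution for as long as a regular one exists.

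\begin{thm}[Weak--strong stability]\label{T2}
Let $d\geq2$. Consider a weak solution with condensate and a regular solution $(\bar\rho,\bar u)$, both on $[0,T]$, and set
\[
\mathcal E(t):=\|\sqrt\rho-\sqrt{\bar\rho}\|_{L^2}^2+\int\rho|u-\bar u|^2\dd x+\int\big(1+|u^c-\bar u|^2+\tr\Theta\big)\dd\rho^c.
\]
Then, for almost every $t\in(0,T)$,
\[
\mathcal E(t)+\int_0^t\|u-\bar u\|_{H^1}^2\dd s\leq C\Big(\|\sqrt{\rho_0}-\sqrt{\bar\rho_0}\|_{L^2}^2+\|\sqrt{\rho_0}(u_0-\bar u_0)\|_{L^2}^2\Big).
\]
The constant depends only on $T,\mu,\nu$, the regular solution, and a bound for the norms in \eqref{data}.
\end{thm}

We now show that mass does concentrate. The data describe a gas that is almost at rest in the unit ball and is surrounded by gas falling inwards at almost constant speed.

\begin{thm}[Concentration of mass]\label{T3}
Let $d\geq3$. There is $\delta=\delta(d)>0$ with the following property. Let $\rho_0$ be radial, let $U_0(x)=-v_0(|x|)x/|x|$, and assume that $(\rho_0-1,U_0)\in H^\infty$ and
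\begin{equation}\label{hyp}
\left\{
\begin{aligned}
&\tfrac12\leq\rho_0\leq2,\qquad |v_0|\leq1,\qquad v_0\geq1-\delta\ \text{ on }[1,8],\\
&v_0(r)/r\ \text{ is nonnegative and nondecreasing on }(0,1],\qquad \textstyle\int_0^1v_0\dd r\leq\delta.
\end{aligned}\right.
\end{equation}
Then there is $\Lambda_0$, depending only on $d$, $\lambda$ and a bound for $\|(\nabla\rho_0,\nabla U_0)\|_{L^\infty}$, such that the following holds for $\Lambda\geq\Lambda_0$.

The regular solution with data $(\rho_0,\Lambda U_0)$ has life span $T^*<4/\Lambda$ and satisfies $|u|\leq\Lambda$. Its flow maps $B_1$ onto a ball $B_{R(t)}$, and $R(t)\to0$ as $t\uparrow T^*$. Consequently $\rho(t)$ converges vaguely to a measure $\mathfrak M^*$ with
\[
\mathfrak M^*(\{0\})\geq\int_{B_1}\rho_0\dd x.
\]
\end{thm}

\begin{rem}
No tuning of the data is involved. Suppose that the inequalities in \eqref{hyp} are strict, and that $h_0=v_0/r$ satisfies $h_0(0)>0$, $h_0''(0)>0$ and $h_0'>0$ on $(0,1]$. Then \eqref{hyp} persists under radial perturbations that are small in $C^3$. So the Dirac mass forms for an open set of radial data.
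\end{rem}

It is essential that the atom appears \emph{at} the first singular time. Indeed, Theorem \ref{T2} then transfers it to every weak solution, radial or not.

\begin{thm}[Failure of the Lions--Feireisl theorem]\label{T4}
Let $d\geq3$, $T>0$ and $E>0$. There is $u_0\in C_c^\infty(\R^d)$ with $\|u_0\|_{L^2}^2\leq E$ such that problem \eqref{PNS} with $\rho_0\equiv1$ has no Lions--Feireisl solution on $[0,T]$.

More precisely, there are $T^*<T$ and $m^*>0$ such that every weak solution with condensate on $[0,T]$ with these data satisfies $\mathfrak M(T^*)(\{0\})=m^*$.
\end{thm}

\begin{cor}[High Mach number limit]\label{C5}
Let $\gamma>1$. For $0<\epsilon<1$, let $(\rho_\epsilon,u_\epsilon)$ be any renormalized finite energy weak solution of the isentropic Navier--Stokes equations with pressure $\epsilon\rho^\gamma$ and the data of Theorem \ref{T4}. Then, for every $r>0$,
\[
\liminf_{\epsilon\to0}\ \operatorname*{ess\,sup}_{0<t<T}\int_{B_r}\rho_\epsilon(t,x)\dd x\geq m^*.
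\]
In particular, no superlinear function of $\rho_\epsilon$ is bounded in $L^\infty(0,T;L^1_{\rm loc})$ uniformly in $\epsilon$.
\end{cor}

\begin{rem}
Theorem \ref{T4} shows that the smallness in critical norms assumed in \cite{LNZ,WWX} cannot be replaced by smallness of the energy, even at the level of weak solutions. Two questions remain open. We do not know whether Theorem \ref{T4} holds for $d=2$, where the key Lemma \ref{L4.4} is not available. We also do not claim that the atom persists after $T^*$ for every continuation.
\end{rem}

\subsection{Strategies in our proofs}
For Theorem \ref{T1}, we remove the gas whose density exceeds a threshold and let it move freely. As the threshold tends to infinity, the momentum is only bounded in $L^1_{\rm loc}$, and the commutator argument of Lions cannot be used. We instead test the momentum equation with nonlinear functions of the velocity, in the spirit of Boccardo and Murat \cite{BM}, multiplied by space--time Lipschitz truncations of Lions' test function. This shows that the defect in the effective flux identity, viewed as a measure in the velocity variable, has no atoms. A separate argument shows that it is purely atomic away from vacuum. Hence it vanishes.

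Theorem \ref{T2} uses the relative energy method, see for instance \cite{FJN}. The Hellinger distance $\|\sqrt\rho-\sqrt{\bar\rho}\|_{L^2}$ replaces the missing potential energy.

In Theorem \ref{T3}, the falling gas drives a converging shell. The danger is that the center blows up before the shell arrives. To exclude this we prove that $h=|u|/r$ is nondecreasing in $r$ inside the shell, so that the center cannot contract faster than the shell. The monotonicity is propagated through all scales by a loop of three estimates.
\begin{itemize}
\item As long as fast gas is adjacent to the shell, a count of sign changes gives the monotonicity of $h$. The momentum balance then shows that the shell is strictly slower than the fast gas.
\item A maximum principle for $-\dv u-\frac54h$ gives $\rho\gtrsim r^{-5/4}$ in the falling gas. Thus the local Reynolds number grows like a power of $1/r$.
\item With these two facts, a barrier shows that the fast gas keeps its speed and stays adjacent to the shell.
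\end{itemize}

\subsection{Structure of our paper}
Section 2 contains the proof of Theorem \ref{T1}, and Section 3 that of Theorem \ref{T2}. In Section 4 we prove Theorems \ref{T3} and \ref{T4} and Corollary \ref{C5}. Sections 3 and 4 are independent of Section 2. Appendix A gathers the auxiliary results.

\section{Global existence for the pressureless Navier--Stokes system}

\subsection{Approximate solutions}
Choose smooth $\rho_{0,n}$ and $u_{0,n}$, $n\geq4$, such that $1/n\leq\rho_{0,n}\leq n$, the pair $(\rho_{0,n}-1,u_{0,n})$ has compact support, and
\[
\sqrt{\rho_{0,n}}-\sqrt{\rho_0}\to0,\qquad \sqrt{\rho_{0,n}}\,u_{0,n}-\sqrt{\rho_0}\,u_0\to0\qquad\text{in }L^2.
\]
Then $u_{0,n}\to u_0$ locally in measure on $\{\rho_0>0\}$, and $\rho_{0,n}|u_{0,n}|^2$ converges in $L^1$. Hence
\begin{equation}\label{tail0}
\lim_{k\to\infty}\sup_n\int_{|u_{0,n}|>k}\rho_{0,n}|u_{0,n}|^2\dd x=0.
\end{equation}
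We use a retarded mollifier, as in \cite{CKN}. For a delay $\tau_n\in(0,1)$, we solve
\begin{equation}\label{app}
\left\{
\begin{aligned}
&\partial_t\rho_n+\dv(\rho_nb_n)=-S_n,\qquad S_n:=\rho_n\min\{(\rho_n/n-1)_+,1\}\,(\dv b_n)_-,\\
&\rho_n(\partial_tu_n+b_n\cdot\nabla u_n)=\mathcal Lu_n,
\end{aligned}\right.
\end{equation}
with the above data. Here $b_n(t)=J_{1/n}*u_n(t-\tau_n)$ for $t\geq\tau_n$, and $b_n(t)=0$ for $t<\tau_n$.

The system is solved on successive intervals of length $\tau_n$. On each of them $b_n$ is known. The first equation is then an ordinary differential equation along the flow of $b_n$, and it gives
\[
\frac1n\exp\Big(-\int_0^t\|\dv b_n\|_{L^\infty}\dd s\Big)\leq\rho_n\leq2n.
\]
The second equation is linear. The estimate obtained by testing with $\partial_tu_n$, together with the method of continuity, gives a solution in $H^1_tL^2\cap L^2_tH^2$.

The removed gas moves freely. We describe the whole gas by the measure $F_n(t)=\rho_n\dd x\otimes\delta_{\xi=u_n}+G_n(t)$ on $\R^d_x\times\R^d_\xi$, where
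\[
\int\phi\dd G_n(t):=\int_0^t\!\!\int S_n(s,x)\,\phi\big(x+(t-s)u_n(s,x),u_n(s,x)\big)\dd x\dd s.
\]
Let $\phi(t,x,\xi)$ be smooth with compact support in $x$. Assume that it is either affine in $\xi$ or bounded together with its derivatives. The chain rule gives
\begin{equation}\label{kin}
\begin{aligned}
\frac{\rm d}{{\rm d}t}\int\phi\dd F_n={}&\int(\partial_t\phi+\xi\cdot\nabla_x\phi)\dd F_n+\int\rho_n(b_n-u_n)\cdot\nabla_x\phi(t,x,u_n)\dd x\\
&-\int A\nabla u_n:\nabla\big[\nabla_\xi\phi(t,x,u_n)\big]\dd x.
\end{aligned}
\end{equation}
By approximation, \eqref{kin} also holds for $\phi=\phi(\xi)$ with $\nabla\phi$ Lipschitz, $\phi(0)=0$ and $\nabla\phi(0)=0$. We put $\sigma_n=\sqrt{\rho_n}$.

\begin{prop}\label{P2.1}
The delays can be chosen so that, for every $T>0$,
\begin{gather}
\int|\xi|^2\dd F_n(t)+2\int_0^t\!\!\int A\nabla u_n:\nabla u_n\dd x\dd s=\int\rho_{0,n}|u_{0,n}|^2\dd x,\label{e1}\\
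\sup_{t\leq T}\big(\|\sigma_n-1\|_{L^2}^2+G_n(t)(\R^{2d})\big)+\|(u_n,b_n)\|_{L^2(0,T;H^1)}\leq C_T,\label{e2}\\
\|b_n-J_{1/n}*u_n\|_{L^2(0,T;H^1)}+\|\sigma_n(b_n-u_n)\|_{L^2(0,T;L^2)}\to0,\label{e3}\\
\lim_{k\to\infty}\sup_{n,t}\int_{|\xi|>k}|\xi|^2\dd F_n(t)=0.\label{e4}
\end{gather}
\end{prop}

\begin{proof}
Identity \eqref{e1} is \eqref{kin} with $\phi=|\xi|^2$. Let $H_n=\|\sigma_n-1\|^2_{L^2}+G_n(t)(\R^{2d})$. Since $\sigma_n\geq2$ wherever $S_n\neq0$, the first equation in \eqref{app} gives
\[
H_n'=-\int(\sigma_n-1)\dv b_n\dd x+\int\frac{S_n}{\sigma_n}\dd x\leq3H_n^{1/2}\|\dv b_n\|_{L^2}.
\]
Together with \eqref{e1} and Lemma \ref{LA.1}, this proves \eqref{e2}.

Fix $n$. On $[0,n]$, estimate \eqref{e1} bounds in turn $\|\dv b_n\|_{L^1L^\infty}$, $\|1/\rho_n\|_{L^\infty}$, $\|u_n\|_{L^\infty L^2}$, $\|b_n\|_{L^\infty}$ and $\|\partial_tu_n\|_{L^2L^2}$, independently of $\tau_n$. So we may choose $\tau_n$ such that $\|b_n-J_{1/n}*u_n\|_{L^2(0,n;H^1)}\leq1/n$. Then $\|b_n-u_n\|_{L^2(0,n;L^2)}\leq C/n$, and \eqref{e3} follows from $\rho_n\leq2n$.

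For \eqref{e4} we use a variant of Hoff's higher moment estimate \cite{Hoff}. For $k>1$, let
\[
g(s)=\min\{\max\{1,s/k\},k\}^\alpha,\qquad \phi(\xi)=\int_0^{|\xi|}sg(s)\dd s.
\]
Since $0\leq sg'\leq\alpha g$, we have $A\nabla u:\nabla(g(|u|)u)\geq(\kappa-C\alpha)g|\nabla u|^2\geq0$ for a small $\alpha=\alpha(d,\mu,\nu)>0$. Thus $\int\phi\dd F_n$ is nonincreasing. As $\phi\geq\frac38k^\alpha|\xi|^2$ for $|\xi|\geq2k^2$, we get
\[
\int_{|\xi|\geq2k^2}|\xi|^2\dd F_n(t)\leq Ck^{-\alpha}+C\int_{|\xi|>k}|\xi|^2\dd F_n(0).
\]
We conclude by \eqref{tail0}.
\end{proof}

We now pass to subsequences without relabeling. Then $u_n$ and $b_n$ converge weakly in $L^2(0,T;H^1)$ to the same limit $u$. The sequence $u_n$ generates a Young measure $\omega_{t,x}$ with mean $u$, and $\rho_n$ generates a Young measure whose action on $\beta$ is denoted by $\bar\beta$.

By \eqref{app}, $\partial_t\sigma_n$ is bounded in $L^2(0,T;W^{-1,1}_{\rm loc})$. Hence $\sigma_n\to\sigma$ in $C([0,T];H^{-1}_{\rm loc})$, and $\sigma_nu_n\rightharpoonup\sigma u$ in $L^2$. We define
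\[
\rho:=\sigma^2.
\]

For $\phi\in C_c^\infty(\R^{2d})$, identity \eqref{kin} bounds $t\mapsto\int\phi\dd F_n(t)$ in $W^{1,1}(0,T)$. By Helly's theorem, $F_n(t)\rightharpoonup F(t)$ for \emph{every} $t$. By \eqref{e4}, this convergence holds against all continuous $\phi$ with compact support in $x$ and $|\phi|\leq C(1+|\xi|^2)$. We write $F(t)={\rm d}x\otimes F_{t,x}+F^s(t)$, where the $x$-marginal of $F^s(t)$ is singular.

\subsection{Structure of the limit velocity}
In the presence of a condensate we do not know that $u_n$ converges strongly. The following substitute will be enough.

\begin{lem}\label{L2.2}
For almost every $(t,x)$, we have $F_{t,x}(\{\xi\})\geq\rho(t,x)$ for $\omega_{t,x}$-almost every $\xi$. In particular, $\omega_{t,x}$ has finite support almost everywhere on $\{\rho>0\}$.
\end{lem}

\begin{proof}
Let $\phi(\xi,\xi')\geq0$ be Lipschitz with compact support, and let $k\geq0$. Since $\rho_n\geq2k\sigma_n-k^2$,
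\[
\int J_\epsilon(x-x')\phi(u_n(t,x),\xi')\dd F_n(t)(x',\xi')\geq\phi(u_n,u_n)\,(2kJ_\epsilon*\sigma_n-k^2)-e_{n,\epsilon},
\]
where
\[
e_{n,\epsilon}(t,x)=C\int J_\epsilon(x-x')\big(1+\sigma_n(t,x')\big)|u_n(t,x')-u_n(t,x)|\dd x'.
\]
By \eqref{e2}, $e_{n,\epsilon}=O(\epsilon)$ in $L^1_{\rm loc}$, uniformly in $n$.

For fixed $\epsilon,t,x$, the function $\xi\mapsto\int J_\epsilon(x-x')\phi(\xi,\xi')\dd F_n(t)$ converges uniformly, and $J_\epsilon*\sigma_n$ converges. We can therefore take weak limits in $n$. We find that the negative part of
\[
\iint J_\epsilon(x-x')\phi(\xi,\xi')\dd F(t)(x',\xi')\dd\omega_{t,x}(\xi)-(2kJ_\epsilon*\sigma-k^2)\int\phi(\xi,\xi)\dd\omega_{t,x}
\]
is $O(\epsilon)$ in $L^1_{\rm loc}$. Let $\epsilon\to0$ and use the differentiation theorem for measures. Do this for countable dense families of $\phi$ and $k$, and then let $k\to\sigma(t,x)$. For almost every $(t,x)$ we obtain
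\[
\omega_{t,x}\otimes F_{t,x}\geq\rho(t,x)\,({\rm id},{\rm id})_\#\omega_{t,x}.
\]
On subsets of the diagonal this reads $\int_EF_{t,x}(\{\xi\})\dd\omega_{t,x}\geq\rho\,\omega_{t,x}(E)$ for every Borel set $E$. This is the first claim. The second follows because $F_{t,x}$ has finite mass.
\end{proof}

\subsection{The effective viscous flux}
For $\beta\in\mathcal B$ and large $n$, we have $\beta'(\rho_n)S_n=0$. Hence
\begin{equation}\label{renn}
\partial_t\beta(\rho_n)+\dv(\beta(\rho_n)b_n)+\big(\rho_n\beta'(\rho_n)-\beta(\rho_n)\big)\dv b_n=0.
\end{equation}
In particular, $\partial_t\beta(\rho_n)$ is bounded in $L^2(0,T;H^{-1})$.

\begin{lem}\label{L2.3}
For every $\beta\in\mathcal B$, we have $\beta(\rho_n)\dv b_n\rightharpoonup\bar\beta\dv u$ in $L^2_{\rm loc}$.
\end{lem}

\begin{proof}
Let $\Upsilon$ be the weak limit of a subsequence of $(\beta(\rho_n)-\bar\beta)\dv b_n$. On $\{\rho=0\}$ we have $\sigma_n\to0$ in $L^1_{\rm loc}$, so $\Upsilon=0$ there. It remains to consider $\{\rho>0\}$.

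\emph{Step 1: the test function.} Let $Q\Subset(0,\infty)\times\R^d$ be a ball. Let $\theta,\tilde\theta\in C_c^\infty(Q)$, with $\tilde\theta=1$ on the support of $\theta$. Put
\[
z_n=\theta\,J_{1/n}*(\beta(\rho_n)-\bar\beta),\qquad \psi_n=\tilde\theta\,\nabla(\Delta-1)^{-1}z_n.
\]
The sequence $z_n$ is bounded and converges weakly to zero, and $\partial_tz_n$ is bounded in $L^2H^{-1}$. Thus $\psi_n\rightharpoonup0$ in the space--time Sobolev space $H^1_0(Q)$, and $\nabla_x\psi_n$ is bounded in $L^4$.

By Rellich's theorem, $\psi_n$, $\dv\psi_n-z_n$ and the antisymmetric part of $\nabla\psi_n$ tend to zero in $L^2$. Integrating by parts shows that $(\nabla u_n)^\top:\nabla\psi_n-\dv u_n\dv\psi_n\to0$ in distributions. Moving the mollifier onto $\dv u_n$ and using \eqref{e3}, we also have $z_n\dv u_n\rightharpoonup\theta\Upsilon$. The three coefficients in \eqref{defA} add up to $\lambda$, so
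\begin{equation}\label{flux1}
A\nabla u_n:\nabla\psi_n\rightharpoonup\lambda\theta\Upsilon.
\end{equation}

For each $i$, the function $f_n^i=\sum_l(A\nabla u_n)_{il}\partial_l\psi_n^i$ is bounded in $L^{4/3}(Q)$. Along a subsequence, define finite signed measures $\mathfrak m_i$ on $Q\times\R$ by
\[
\int\varphi\dd\mathfrak m_i=\lim_n\int_Q\varphi(t,x,u_n^i)f_n^i\dd x\dd t.
\]
The $(t,x)$-marginal of $\mathfrak m_i$ is the weak limit of $f_n^i$. By H\"older's inequality, $\mathfrak m_i$ is absolutely continuous with respect to ${\rm d}t\dd x\otimes\omega^i_{t,x}$, where $\omega^i_{t,x}$ is the $i$-th marginal of $\omega_{t,x}$.

\emph{Step 2: an estimate for $\mathfrak m_i$.} Let $\psi_{n,j}$ be the Lipschitz truncations given by Lemma \ref{LA.3}. Since $\nabla_x\psi_n$ is bounded in $L^4$,
\[
\epsilon_j:=\limsup_n\|\nabla_x(\psi_n-\psi_{n,j})\|_{L^2}\to0\qquad\text{as }j\to\infty.
\]
After extending $\psi_{n,j}$ by zero and mollifying it slightly, we may assume that it is smooth.

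Given $\varphi\in C_c^\infty(Q\times\R)$, let $\Phi(t,x,s)=\int_{-\infty}^s\varphi(t,x,s')\dd s'$. We take $\phi=\psi^i_{n,j}(t,x)\Phi(t,x,\xi_i)$ in \eqref{kin} and integrate in time. The terms in which $\psi_{n,j}$ is not differentiated are bounded by $C_\varphi\|\psi_{n,j}\|_{L^\infty}$, and so tend to zero as $n\to\infty$. This includes the term that is quadratic in $\nabla u_n$. The remaining parts of the first two integrals in \eqref{kin} are bounded by $C\|\nabla_{t,x}\psi_{n,j}\|_{L^\infty}\|\Phi\|_{L^\infty}$. Therefore
\begin{equation}\label{flux2}
\Big|\int\varphi\dd\mathfrak m_i\Big|\leq C_j\sup_{t,x}\int_\R|\varphi(t,x,s)|\dd s+C\epsilon_j\|\varphi\|_{L^\infty},
\end{equation}
where $C$ is independent of $j$, and both constants are independent of $\varphi$.

\emph{Step 3: conclusion.} Let $K\subset Q\times\R$ be a compact set whose sections at fixed $(t,x)$ are finite. Let $K_\epsilon$ be its closed $\epsilon$-neighborhood. The Lebesgue measure of the section of $K_\epsilon$ is upper semicontinuous in $(t,x)$ and decreases to zero as $\epsilon\downarrow0$. By Dini's theorem it tends to zero uniformly.

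Take $\mathbf 1_K\leq\varphi\leq\mathbf 1_{K_\epsilon}$ in \eqref{flux2}. Letting $\epsilon\to0$ and then $j\to\infty$ gives $\mathfrak m_i(K)=0$. By inner regularity, $\mathfrak m_i$ vanishes on every Borel set with finite sections. By Lemma \ref{L2.2} and absolute continuity, the restriction of $\mathfrak m_i$ to $\{\rho>0\}\times\R$ is carried by such a set, so it is zero. Now \eqref{flux1} gives $\theta\Upsilon=0$ on $\{\rho>0\}$.
\end{proof}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem \ref{T1}]
For $\beta\in\mathcal B$, the function $s\beta'-\beta$ also belongs to $\mathcal B$, and $\beta(\rho_n)\to\bar\beta$ in $C([0,T];H^{-1}_{\rm loc})$. By \eqref{renn} and Lemma \ref{L2.3},
\[
\partial_t\bar\beta+\dv(\bar\beta u)+\overline{(s\beta'-\beta)}\dv u=0,\qquad \bar\beta|_{t=0}=\beta(\rho_0).
\]
Let $\beta$ tend to $\sqrt s$ as in the proof of Lemma \ref{LA.2}. Since $\overline{\sqrt s}=\sigma$, dominated convergence shows that $\sigma$ satisfies \eqref{sqrt}. By Lemma \ref{LA.2}, $\rho$ satisfies \eqref{ren}.

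Next, consider the matrix-valued measure in $x$
\[
\mathbf R(t):=\int_{\R^d_\xi}(1,\xi)\otimes(1,\xi)\dd F(t)-\rho\,(1,u)\otimes(1,u)\dd x.
\]
It is nonnegative for almost every $t$, because $\sigma_n(1,u_n)\rightharpoonup\sigma(1,u)$ in $L^2_{\rm loc}$. Let $\rho^c=\mathbf R_{00}$. The sum of $(\sigma_n-1)^2$ and the $x$-marginal of $G_n$ converges vaguely to $(\sigma-1)^2+\rho^c$. So \eqref{e2} gives the bounds in Definition \ref{D1}(i).

We claim that $\mathbf R\ll\rho^c$. The singular part of $\mathbf R$ consists of moments of $F^s$, so it is absolutely continuous with respect to the singular part of $\rho^c$. At almost every point where the Lebesgue density of $\rho^c$ vanishes, $F_{t,x}$ has total mass $\rho$. If $\rho=0$ there, then $F_{t,x}=0$. If $\rho>0$, Lemma \ref{L2.2} forces $\omega_{t,x}=\delta_u$ and $F_{t,x}=\rho\delta_u$. In both cases the Lebesgue density of $\mathbf R$ vanishes, which proves the claim. We may thus write
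\[
\mathbf R=\rho^c\begin{pmatrix}1&(u^c)^\top\\ u^c&u^c\otimes u^c+\Theta\end{pmatrix},\qquad\Theta\geq0.
\]
Taking $\phi$ affine in $\xi$ in \eqref{kin}, and using \eqref{e3} and \eqref{e4}, we obtain \eqref{weak}. Inequality \eqref{energy} follows from \eqref{e1} by lower semicontinuity.

Finally, suppose that a weak solution with condensate has $\rho\in L^2_{\rm loc}([0,T]\times\R^d)$. Letting $\beta(s)\to s$ in \eqref{ren} shows that $\partial_t\rho+\dv(\rho u)=0$ with initial value $\rho_0$. Then $\partial_t\rho^c+\dv(\rho^cu^c)=0$, with zero initial value and a flux of finite total mass. Hence $\rho^c=0$.
\end{proof}

\section{Weak--strong stability of the pressureless Navier--Stokes system}
In this section $\sigma=\sqrt\rho$, $\bar\sigma=\sqrt{\bar\rho}$ and $\widetilde u=u-\bar u$. We split $\mathcal E=\mathcal H+\mathcal K$, where
\[
\mathcal H=\|\sigma-\bar\sigma\|_{L^2}^2+\rho^c(\R^d),\qquad
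\mathcal K=\int\rho|\widetilde u|^2\dd x+\int\big(|u^c-\bar u|^2+\tr\Theta\big)\dd\rho^c.
\]
The values at $t=0$ are computed from the data, with $\rho^c=0$.

\begin{lem}\label{L3.1}
For almost every $t$,
\begin{equation}\label{H}
\mathcal H(t)=\mathcal H(0)-\int_0^t\!\!\int(\sigma-\bar\sigma)\big(\bar\sigma\dv\widetilde u+2\widetilde u\cdot\nabla\bar\sigma\big)\dd x\dd s.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{LA.2}, both $(\sigma,u)$ and $(\bar\sigma,\bar u)$ satisfy \eqref{sqrt}. As $\bar\sigma$ is smooth,
\begin{align*}
\partial_t(\sigma\bar\sigma)+\dv(\sigma\bar\sigma u)&=\tfrac12\sigma\bar\sigma\dv\widetilde u+\sigma\widetilde u\cdot\nabla\bar\sigma,\\
\partial_t\bar\sigma^2+\dv(\bar\sigma^2u)&=\bar\sigma^2\dv\widetilde u+2\bar\sigma\widetilde u\cdot\nabla\bar\sigma.
\end{align*}
Combining these identities with the first equation in \eqref{weak} gives
\[
\partial_t\big((\sigma-\bar\sigma)^2+\rho^c\big)+\dv\big((\sigma-\bar\sigma)^2u+\rho^cu^c\big)=-(\sigma-\bar\sigma)\big(\bar\sigma\dv\widetilde u+2\widetilde u\cdot\nabla\bar\sigma\big).
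\]
The flux has finite total mass, since $(\sigma-\bar\sigma)^2|u|\leq|\sigma-\bar\sigma|(\sigma|u|+\bar\sigma|u|)$. We may therefore integrate over $\R^d$.
\end{proof}

\begin{lem}\label{L3.2}
For almost every $t$,
\begin{equation}\label{K}
\mathcal K(t)+2\kappa\int_0^t\|\nabla\widetilde u\|_{L^2}^2\dd s\leq\mathcal K(0)+C\int_0^t\big(\mathcal E+\mathcal E^{1/2}\|\widetilde u\|_{L^2}\big)\dd s.
\end{equation}
\end{lem}

\begin{proof}
Both $\rho-1$ and $\rho u$ belong to $L^\infty(0,T;L^1+L^2)$. So we may test the equations \eqref{weak} with $|\bar u|^2$ and $-2\bar u$, respectively. We add the results to \eqref{energy}. Put $\bar a=\partial_t\bar u+\bar u\cdot\nabla\bar u$, so that $\mathcal L\bar u=\bar\rho\bar a$, and put $\widetilde u^c=u^c-\bar u$. We obtain
\begin{align*}
\mathcal K(t)+2\int_0^t\!\!\int A\nabla\widetilde u:\nabla\widetilde u\leq{}&\mathcal K(0)-2\int_0^t\!\!\int\nabla\bar u:\big(\rho\,\widetilde u\otimes\widetilde u+\rho^c(\widetilde u^c\otimes\widetilde u^c+\Theta)\big)\\
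&-2\int_0^t\!\!\int\bar a\cdot\big((\rho-\bar\rho)\widetilde u+\rho^c\widetilde u^c\big).
\end{align*}
The first space integral on the right is at most $C\mathcal K$ in absolute value. Since $\rho-\bar\rho=(\sigma-\bar\sigma)(\sigma+\bar\sigma)$, the second is at most $C\mathcal H^{1/2}(\mathcal K^{1/2}+\|\widetilde u\|_{L^2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Apply \eqref{H} first with $(\bar\rho,\bar u)=(1,0)$. Together with \eqref{energy}, it bounds $\|\sigma-1\|_{L^\infty(0,T;L^2)}$ in terms of $T$ and the data. Lemma \ref{LA.1} then gives
\[
\|\widetilde u\|_{H^1}\leq C\big(\mathcal K^{1/2}+\|\nabla\widetilde u\|_{L^2}\big).
\]
Adding \eqref{H} and \eqref{K} and using Young's inequality, we get
\[
\mathcal E(t)+\kappa\int_0^t\|\nabla\widetilde u\|^2_{L^2}\dd s\leq\mathcal E(0)+C\int_0^t\mathcal E\dd s.
\]
Gronwall's lemma completes the proof.
\end{proof}

\section{Concentration of mass for the pressureless Navier--Stokes system}
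Throughout this section $d\geq3$.

\subsection{The radial equations}
By uniqueness, the regular solution in Theorem \ref{T3} is radial. Its velocity is a gradient, so $\mathcal Lu=\lambda\Delta u$. We replace $(\rho,u)$ by $(\rho,\Lambda^{-1}u)(t/\Lambda,x)$. The data become $(\rho_0,U_0)$, and the momentum equation becomes
\[
\dot u=D\Delta u,\qquad D:=\eps/\rho,\qquad\eps:=\lambda/\Lambda.
\]
We still denote the life span by $T^*$, and we always take $t<\min\{T^*,4\}$.

The parameters are chosen in the following order. First,
\[
a=2^{-d-9}\,9^{1-d},\qquad\eta=a/4.
\]
Then $\delta\leq a/16$ is taken small depending on $d$. Finally $\eps$ is taken small. Constants $C$ may depend on $d$, $\delta$ and the bound for $\|(\nabla\rho_0,\nabla U_0)\|_{L^\infty}$, but not on $\eps$. Constants $C_d$ depend only on $d$.

Write $u=-v(t,r)x/r$, so that $\dot f=\partial_tf-v\partial_rf$ for radial functions $f$. Set
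\[
h=\frac vr,\qquad p=-\dv u=v_r+(d-1)h=dh+rh_r,\qquad \cA=\partial_r^2+\frac{d-1}r\partial_r-\frac{d-1}{r^2}.
\]
The system reads
\begin{equation}\label{rad}
\dot\rho=p\rho,\qquad\dot v=Dp_r=D\cA v.
\end{equation}
Differentiating, we find
\begin{align}
\dot p-\dv(D\nabla p)&=v_r^2+(d-1)h^2,\label{eqp}\\
\dot h-\dv(D\nabla h)&=h^2-(D_r-2D/r)h_r.\label{eqh}
\end{align}
For \eqref{eqh} we used $\dot h=h^2+Dp_r/r$ and $\Delta h=(p_r-2h_r)/r$.

We need two more quantities. The first is $w:=v+D_r$, a radial version of the classical one-dimensional effective velocity \cite{Kanel}. From $\dot D=-pD$ we get
\begin{equation}\label{eqw}
\dot w=(d-1)h(v-w).
\end{equation}
The second is $W_\tau:=r-(\tau-t)v$, the position that a particle would reach at time $\tau$ in free flight. Since $\cA r=0$,
\begin{equation}\label{eqW}
\dot W_\tau=D\cA W_\tau.
\end{equation}

Let $C_0=\|\dv U_0\|_{L^\infty}$. By \eqref{hyp}, $W_1\geq0$ at $t=0$. The maximum principle, applied to $|u|^2$, $p$ and $W_1$, gives
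\begin{equation}\label{basic}
|v|\leq1,\qquad p\geq-C_0,\qquad D\leq C\eps,\qquad h\leq\frac1{1-t}\ \text{ for }t<1.
\end{equation}
The third bound follows from the second, whose one-dimensional counterpart is in \cite{Boudin}.

Let $X(t,y)$ be the radius at time $t$ of the particle starting at radius $y$. It is increasing in $y$. Put
\[
m(y)=\int_0^y\rho_0r^{d-1}\dd r,\qquad P(t,y)=\int_0^yv(t,X(t,y'))\dd m(y').
\]
In the variable $r=X(t,y)$ we have ${\rm d}m=\rho r^{d-1}\dd r$. The next lemma is a viscous form of the center of mass argument for sticky particles \cite{ERS}.

\begin{lem}\label{L4.1}
For small $\eps$ we have $T^*<4$, and
\begin{equation}\label{Plow}
P(t,1)\geq2^{-d-5}t-C\eps/t\qquad\text{for }0<t<T^*.
\end{equation}
\end{lem}

\begin{proof}
Let $y\leq3$ and $X=X(t,y)\leq7$. Integrating by parts twice and using \eqref{basic}, we get
\begin{equation}\label{Pmon}
\partial_tP=\eps\int_0^Xp_rr^{d-1}\dd r=\eps\Big[X^{d-1}p-(d-1)X^{d-2}v-(d-1)\int_0^Xr^{d-3}v\dd r\Big]\geq-C\eps.
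\end{equation}
Also $\partial_t\int_0^yX\dd m=-P(t,y)$. Hence
\[
0\leq\int_0^3X\dd m\leq3m(3)-t(1-\delta)\big(m(3)-m(1)\big)+C\eps.
\]
Since $m(1)\leq2/d$ and $m(3)-m(1)\geq13/d$, this gives $t(1-\delta)\leq45/13+C\eps$. So $T^*<4$.

Let $\theta=t/8$ and $I=\int_0^tP(s,1)\dd s$. Let $m_-$ and $m_+$ be the masses of the label intervals $(1-\theta,1)$ and $(1,1+\theta)$. Both are at least $2^{-d}\theta$. By \eqref{Pmon} at $y=1\pm\theta$,
\begin{align*}
\int_1^{1+\theta}X\dd m&\leq m_+\big(1+\theta-t(1-\delta)\big)+I+C\eps,\\
\int_{1-\theta}^1X\dd m&\geq m_-(1-\theta)-I-C\eps.
\end{align*}
The mean of $X$ over the inner interval is at most its mean over the outer one. Therefore
\[
(I+C\eps)\Big(\frac1{m_+}+\frac1{m_-}\Big)\geq t(1-\delta)-2\theta\geq\frac t2.
\]
Thus $I\geq2^{-d-5}t^2-C\eps$. Finally, $I\leq tP(t,1)+C\eps$ by \eqref{Pmon}.
\end{proof}

\subsection{Persistence of the converging shell}
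We follow the particle that starts at radius $1$. Define
\[
R(t)=X(t,1),\qquad V(t)=v(t,R(t))=-R'(t),
\]
and
\[
\bar R(t)=\begin{cases}1,&t\leq\eta,\\ R(t)/R(\eta),&t\geq\eta,\end{cases}\qquad\quad\Gamma(t)=(1+\eta)\bar R(t).
\]

\begin{prop}\label{P4.2}
Let $\delta$ and then $\eps$ be small enough. Let $t_1<T^*$, and assume that
\begin{equation}\label{boot}
v(t,r)\geq1-4\delta\qquad\text{for }\ \Gamma(t)\leq r\leq7-t,\quad 0\leq t\leq t_1,
\end{equation}
and that $\Gamma\leq2$ on $[0,t_1]$. Then $v\geq1-3\delta$ on the same set, and $\Gamma\leq1+\eta$. Moreover, $R$ is nonincreasing on $[0,t_1]$, and
\begin{equation}\label{hbound}
\|h(t)\|_{L^\infty}\leq2/R(t)\qquad\text{for }t\leq t_1.
\end{equation}
\end{prop}

The proof rests on Lemmas \ref{L4.3}--\ref{L4.5}, in which the assumptions of the proposition are in force.

Let $\Omega=\{0\leq t\leq t_1,\ 0\leq r\leq7-t\}$. By \eqref{boot} and the maximum principle, $v\geq0$ in $\Omega$. In particular $R$ is nonincreasing. Since $1-\eta\leq R\leq1$ for $t\leq\eta$,
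\begin{equation}\label{geom}
R\leq\bar R\leq1,\qquad\Gamma\leq\frac{1+\eta}{1-\eta}R.
\end{equation}
As $v\leq1$, the quantity $r+t$ is nondecreasing along trajectories. So backward trajectories from points of $\Omega$ stay in $\Omega$.

\begin{lem}\label{L4.3}
For $\eta\leq t\leq t_1$ the following statements hold.
\begin{itemize}
\item[(a)] $V(t)\leq1-2a$.
\item[(b)] $h(t,\cdot)$ is nondecreasing on $(0,R(t)]$, and $h(t,r)\geq h(t,R(t))$ for $R(t)\leq r\leq\Gamma(t)$.
\item[(c)] If $0<r\leq7-t$ and $h_r(t,r)<0$, then $v(t,r)\geq1-a$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $t\in[\eta,t_1]$ such that $V\leq1-a$ on $[\eta,t)$. This condition is empty for $t=\eta$. We prove (a)--(c) at time $t$. Because of (a), the lemma then follows by continuity.

\emph{Step 1: monotonicity.} Let $h_*=(1-a)/R(t)$, and let $\tau>t+1/h_*$. The function $s+R(s)/(1-a)$ is nondecreasing on $[\eta,t]$. Moreover $(1+\eta)(1-a)\leq(1-\eta)(1-4\delta)$. By \eqref{geom}, and since $\Gamma$ is constant on $[0,\eta]$,
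\[
s+\frac{\Gamma(s)}{1-4\delta}\leq t+\frac{R(t)}{1-a}<\tau\qquad\text{for }0\leq s\leq t.
\]
Hence $W_\tau(s,\Gamma(s))<0$ for $s\leq t$, by \eqref{boot}. Likewise $W_\tau(0,\cdot)<0$ on $[1,\Gamma(0)]$, while $W_\tau(0,r)/r$ is nonincreasing on $(0,1]$.

By Lemma \ref{LA.5}, there are no radii $r<r'\leq\Gamma(t)$ with $h(t,r)>1/(\tau-t)>h(t,r')$. Here $1/(\tau-t)$ is an arbitrary number in $(0,h_*)$, and $h\geq0$. Thus
\begin{equation}\label{mono}
\min\{h(t,\cdot),h_*\}\ \text{ is nondecreasing on }(0,\Gamma(t)].
\end{equation}
In particular,
\begin{equation}\label{layer}
v(t,r)\geq\widetilde V:=\min\{V(t),1-a\}\qquad\text{for }R(t)\leq r\leq\Gamma(t).
\end{equation}

\emph{Step 2: the momentum deficit.} Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,6]$ and $\chi=0$ on $[7,\infty)$. Put $Z(s)=\int(1-v)\chi(r+s)\dd m$. By \eqref{rad},
\[
Z'(s)=-\eps\int_0^\infty v\,\cA[\chi(r+s)]\,r^{d-1}\dd r+\int(1-v)^2\chi'(r+s)\dd m\geq-C\eps-C_d\delta^2.
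\]
Here we used \eqref{boot} on the support of $\chi'(r+s)$, and the fact that the mass in $\{r\leq7-s\}$ is at most $m(7)$.

By \eqref{hyp}, $Z(0)\geq m(1)-2\delta$. We now split $Z(t)$ into three parts.
\begin{itemize}
\item The region $r\leq R(t)$ contributes exactly $m(1)-P(t,1)$.
\item The region $r\geq\Gamma(t)$ contributes at most $C_d\delta$, by \eqref{boot}.
\item The particles in $[R(t),\Gamma(t)]$ have labels in $[1,1+\eta+t]\subset[1,1+2t]$. Their mass is at most $4\cdot9^{d-1}t$.
\end{itemize}
Using \eqref{layer} and \eqref{Plow}, we get
\[
4\cdot9^{d-1}t\,(1-\widetilde V)\geq2^{-d-5}t-C_d\delta-C\eps\geq2^{-d-6}t,
\]
where the last inequality holds for small $\delta$ and $\eps$, since $t\geq\eta$. Thus $\widetilde V\leq1-2a$, which is (a).

Now $h(t,R(t))<h_*$, so \eqref{mono} gives (b). If $r<\Gamma(t)$ and $h_r(t,r)<0$, then \eqref{mono} forces $h(t,r)\geq h_*$. Hence $r>R(t)$ and $v\geq rh_*\geq1-a$. For $r\geq\Gamma(t)$, statement (c) follows from \eqref{boot}.
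\end{proof}

\begin{lem}\label{L4.4}
We have $D(t,r)\leq C\eps r^{5/4}$ for $R(t)\leq r\leq7-t$ and $t\leq t_1$.
\end{lem}

\begin{proof}
Initially $w\leq1+C\eps\leq7/6$. Since $h\geq0$ and $v\leq1$ in $\Omega$, equation \eqref{eqw} gives $w\leq7/6$ in $\Omega$.

Let $g=p-\frac54h$. By \eqref{eqp} and \eqref{eqh},
\begin{equation}\label{eqg}
\dot g-\dv(D\nabla g)=v_r^2+\Big(d-\frac94\Big)h^2+\frac54\Big(w-v-\frac{2D}r\Big)h_r.
\end{equation}
Consider a point of $\Omega$ with $t\geq\eta$ and $g<0$. Since $g=(d-\frac54)h+rh_r$ and $h\geq0$, we have $r>0$ and $h_r<0$ there. Lemma \ref{L4.3}(c) gives $v\geq5/6$, and hence $w-v\leq\frac25v$. Using $rh_r=v_r-h$ and $d\geq3$, we see that the right-hand side of \eqref{eqg} is at least
\[
v_r^2+\frac34h^2+\frac12h(v_r-h)=v_r^2+\frac12hv_r+\frac14h^2>0.
\]
By \eqref{basic}, $g\geq-C_0-3$ for $t\leq\eta$, and also on the boundary $r=7-t$. The maximum principle therefore gives $g\geq-C_0-3$ in all of $\Omega$.

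Finally, $g$ is the material derivative of $\log(\rho r^{5/4})$. The particles under consideration start at radii $y\geq1$, where $\rho_0y^{5/4}\geq1/2$. Hence $\rho r^{5/4}\geq1/C$.
\end{proof}

\begin{lem}\label{L4.5}
We have $v(t,r)\geq1-3\delta$ for $\Gamma(t)\leq r\leq7-t$ and $t\leq t_1$.
\end{lem}

\begin{proof}
Choose a smooth nondecreasing function $\phi$ such that $\phi=0$ on $[0,1]$, $\phi=1$ on $[1+\eta,\infty)$, and $\phi$ is convex on $\{\phi\leq1/2\}$. Choose a smooth nondecreasing function $\zeta$ such that $\zeta=0$ on $(-\infty,7]$ and $\zeta(8)=2$. On $\{0\leq r\leq8-t\}$, define
\[
\underline v=\phi\Big(\frac r{\bar R(t)}\Big)\psi(r)-\zeta(r+t)-\frac\delta5(1+t),\qquad\psi(r)=1-2\delta+\frac\delta2r^{1/4}.
\]
Since $t<4$, it is enough to prove $v>\underline v$.

We have $\psi\leq1-\delta$, so the inequality holds at $t=0$. It holds for $r\leq\bar R$, where $v\geq0>\underline v$. It also holds at $r=8-t$, where $\underline v<-1$. Suppose that it fails. Then there is a first contact point, with $t>0$ and $\bar R<r<8-t$. At this point
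\begin{equation}\label{contact}
\dot{\underline v}\geq\dot v=D\cA v\geq D\cA\underline v,
\end{equation}
where time derivatives are taken from the left.

Let $H=-\bar R'/\bar R$. Then $H=0$ for $t\leq\eta$, and $H=h(t,R(t))$ for $t>\eta$. We compute
\[
\dot{\underline v}=\psi\phi'\frac r{\bar R}(H-h)-\frac\delta8\phi\,v\,r^{-3/4}-\zeta'(1-v)-\frac\delta5.
\]
The first term is nonpositive, by $v\geq0$ for $t\leq\eta$ and by Lemma \ref{L4.3}(b) for $t>\eta$. The third term is also nonpositive. Since $\psi_r\geq0$ and $\Delta\psi\geq0$, we arrive at
\[
\dot{\underline v}\leq-\frac\delta8\phi\,v\,r^{-3/4}-\frac\delta5,\qquad\cA\underline v\geq\psi\,\cA[\phi(r/\bar R)]-\cA[\zeta(r+t)].
\]
We have $\cA[\phi(r/\bar R)]\geq-C/r^2$ everywhere. Where $\phi\leq1/2$, convexity gives $s\phi'(s)\geq\phi(s)$, and so $\cA[\phi(r/\bar R)]\geq0$. There are three cases.
\begin{itemize}
\item If $r\leq7-t$ and $\phi\leq1/2$, then $\dot{\underline v}<0\leq D\cA\underline v$.
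\item If $r\leq7-t$ and $\phi>1/2$, then $v=\underline v\geq1/4$, so $\dot{\underline v}\leq-\frac\delta{64}r^{-3/4}$. Lemma \ref{L4.4} gives $D\cA\underline v\geq-C\eps r^{-3/4}$.
\item If $r>7-t$, then $r>3$ and $\dot{\underline v}\leq\delta/8-\delta/5$. By \eqref{basic}, $D\cA\underline v\geq-C\eps$.
\end{itemize}
For small $\eps$, each case contradicts \eqref{contact}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P4.2}]
In view of \eqref{geom} and Lemma \ref{L4.5}, only \eqref{hbound} remains to be proved. For $r\geq R$ we have $|h|\leq1/R$. For $r\leq R$ and $t\geq\eta$, Lemma \ref{L4.3}(b) gives $0\leq h\leq V/R\leq1/R$. For $r\leq R$ and $t\leq\eta$, \eqref{basic} gives $0\leq h\leq2$.
\end{proof}

\subsection{Formation of the Dirac mass}
We need a continuation criterion in terms of $h$ alone.

\begin{lem}\label{L4.6}
The function $h$ is unbounded on $[0,T^*)\times\R^d$.
\end{lem}

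\begin{proof}
Suppose that $h$ is bounded. In this proof constants may depend on $\eps$ and on the solution. Since $\partial_t\log X=-h$, the ratio $y/X$ is bounded. By \eqref{eqw}, $w$ is bounded, and so is $D_r=w-v$. It follows that
\[
\partial_y\log\rho(t,X(t,y))=-\eps^{-1}\rho_0(y)\,(y/X)^{d-1}D_r
\]
is bounded.

Let $\mathcal J=\rho_0/\rho(t,X)$ be the Jacobian of the flow. The energy identity gives
\[
\|\sqrt{\mathcal J}-1\|_{L^2(\R^d)}\leq\frac12\int_0^t\|\dv u\|_{L^2}\dd s\leq C.
\]
Hence every ball of some fixed radius contains a point where $\mathcal J\geq1/4$. With the Lipschitz bound above, this shows that $\rho$ is bounded. Together with \eqref{basic} and the bound on $D_r$, we find that $\rho$, $1/\rho$ and $\nabla\rho$ are bounded.

Each component of $u$ is a bounded solution of the scalar equation $\partial_tf+u\cdot\nabla f=D\Delta f$. This equation is uniformly parabolic, with bounded drift and bounded $\nabla D$. The interior gradient estimate \cite[Chapter III]{LSU} bounds $\nabla u$ up to time $T^*$. Then $D$ is Lipschitz in $(t,x)$, and the Schauder estimates \cite[Chapter IV]{LSU} bound $\nabla^2u$. Since $T^*<\infty$, this contradicts Lemma \ref{LA.4}.
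\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By \eqref{hyp}, the assumptions of Proposition \ref{P4.2} hold for small $t_1$. The proposition improves them, so by continuity they hold for all $t_1<T^*$. Thus $R$ is nonincreasing and \eqref{hbound} holds on $[0,T^*)$. Lemma \ref{L4.6} now forces $R(t)\to0$ as $t\uparrow T^*$.

Since $|u|\leq1$, the flow converges uniformly as $t\uparrow T^*$. Hence $\rho(t)$ converges vaguely to the image of $\rho_0\dd x$ under the limit map. This map sends $B_1$ to the origin. Returning to the original time variable completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Take $\rho_0\equiv1$ and $v_0\in C_c^\infty((1-\delta,9))$ with $0\leq v_0\leq1$ and $v_0\geq1-\delta$ on $[1,8]$, and such that $v_0/r$ is nondecreasing on $(0,1]$. Fix $\Lambda\geq\Lambda_0$ and consider the solution given by Theorem \ref{T3}.

System \eqref{PNS} is invariant under
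\[
(\rho,u)\mapsto(\rho,\ell^{-1}u)(t/\ell^2,x/\ell).
\]
This scaling multiplies the energy by $\ell^{d-2}$ and the life span by $\ell^2$. For small $\ell$ we obtain a regular solution $(\bar\rho,\bar u)$ with energy at most $E$ and life span $T^*<T$. Its density converges, as $t\uparrow T^*$, to a measure $\mathfrak M^*$ with an atom of mass $m^*>0$ at the origin.

Consider any weak solution with condensate with the same data. Theorem \ref{T2}, applied on $[0,T']$ for each $T'<T^*$, gives $\mathfrak M(t)=\bar\rho(t)\dd x$ for $t<T^*$. By continuity, $\mathfrak M(T^*)=\mathfrak M^*$. This measure is not a function.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C5}]
Let $\Pi(\rho)=(\rho^\gamma-1-\gamma(\rho-1))/(\gamma-1)\geq0$. The solutions $(\rho_\epsilon,u_\epsilon)$ satisfy Definition \ref{D1} with $\rho^c=0$ and two changes. The term $\epsilon\nabla\rho_\epsilon^\gamma$ is added to the left-hand side of the momentum equation, and $2\epsilon\int\Pi(\rho_\epsilon)\dd x$ is added to the left-hand side of \eqref{energy}.

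Compare them with the regular solution $(\bar\rho,\bar u)$ on $[0,T']$, where $T'<T^*$. Lemma \ref{L3.1} is unchanged. In Lemma \ref{L3.2} the only new term on the right is the time integral of
\[
-2\epsilon\int(\rho_\epsilon^\gamma-1)\dv\bar u\dd x\leq C\epsilon\int\Pi(\rho_\epsilon)\dd x+C\epsilon(1+\mathcal E).
\]
Gronwall's lemma for $\mathcal E+2\epsilon\int\Pi(\rho_\epsilon)\dd x$ gives $\mathcal E\leq C\epsilon$ on $[0,T']$. Hence $\rho_\epsilon\to\bar\rho$ in $L^\infty(0,T';L^1_{\rm loc})$. It remains to let $T'\uparrow T^*$.
\end{proof}

\appendix
\section{Analytic tools}
We begin with a Poincar\'e inequality that allows vacuum.

\begin{lem}\label{LA.1}
If $\sigma\geq0$, $\sigma-1\in L^2$ and $f\in H^1(\R^d)$, then
\[
\|f\|_{L^2}\leq C\big(\|\sigma f\|_{L^2}+\|\sigma-1\|_{L^2}^{2/d}\|\nabla f\|_{L^2}\big).
\]
\end{lem}

\begin{proof}
The set $E=\{\sigma<1/2\}$ has measure at most $4\|\sigma-1\|^2_{L^2}$. The H\"older and Gagliardo--Nirenberg inequalities give $\|f\|_{L^2(E)}\leq C|E|^{1/(2d)}\|f\|_{L^2}^{1/2}\|\nabla f\|_{L^2}^{1/2}$. Outside $E$ we have $|f|\leq2\sigma|f|$. We conclude by Young's inequality.
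\end{proof}

\begin{lem}\label{LA.2}
Let $\sigma=\sqrt\rho\in L^\infty(0,T;L^2_{\rm loc})$, $\rho_0\in L^1_{\rm loc}$ and $u\in L^2(0,T;H^1)$. Then property {\rm(iii)} of Definition \ref{D1} is equivalent to
\begin{equation}\label{sqrt}
\partial_t\sigma+\dv(\sigma u)=\tfrac12\sigma\dv u,\qquad\sigma|_{t=0}=\sqrt{\rho_0}.
\end{equation}
\end{lem}

\begin{proof}
Choose $\beta_k\in\mathcal B$ such that $\beta_k\to\sqrt s$ and $s\beta_k'\to\frac12\sqrt s$ pointwise, with $|\beta_k|+|s\beta_k'|\leq C(1+\sqrt s)$. Then \eqref{ren} gives \eqref{sqrt} by dominated convergence.

Conversely, mollify \eqref{sqrt} in $x$. Since $\sigma$ and $\nabla u$ are locally square integrable, the commutator $\dv((J_\epsilon*\sigma)u)-J_\epsilon*\dv(\sigma u)$ tends to zero in $L^1_{\rm loc}$, by the lemma of DiPerna and Lions \cite{DL}. Apply the chain rule to $\beta((J_\epsilon*\sigma)^2)$ and let $\epsilon\to0$.
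\end{proof}

\begin{lem}[Lipschitz truncation, {\cite[Section 2]{DMS}}]\label{LA.3}
Let $Q\subset\R^N$ be a ball, and let $\psi_n\rightharpoonup0$ in $H_0^1(Q)$. There are $\psi_{n,j}\in W_0^{1,\infty}(Q)$ such that, for each $j$,
\[
\lim_n\|\psi_{n,j}\|_{L^\infty}=0,\qquad\sup_n\|\nabla\psi_{n,j}\|_{L^\infty}<\infty,
\]
and
\[
\lim_{j\to\infty}\limsup_{n\to\infty}\int_{\{\psi_{n,j}\neq\psi_n\}}\big(1+|\nabla\psi_{n,j}|^2\big)=0.
\]
\end{lem}

\begin{lem}[Local theory]\label{LA.4}
If $(\rho_0-1,u_0)\in H^\infty$ and $\rho_0>0$, then \eqref{PNS} has a unique maximal regular solution on an interval $[0,T^*)$. If $T^*<\infty$, then one of $\rho$, $1/\rho$, $\nabla\rho$, $u$, $\nabla u$, $\nabla^2u$ is unbounded.
\end{lem}

This is a weak form of the classical local theory for the barotropic equations, which applies to any smooth pressure law; see \cite[Chapter 10]{BCD}. Indeed, as long as the listed quantities are bounded, the usual commutator estimates give a linear Gronwall inequality for each $H^s$ norm of $(\rho-1,u)$.

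Finally, we need an elementary case of Sturm's principle on sign changes; see \cite{Angenent} for the general theory. We use the notation of Section 4.

\begin{lem}\label{LA.5}
Let $\Gamma$ be positive and continuous on $[0,t]$. Let $W$ be a smooth solution of $\dot W=D\cA W$ with $W(s,0)=0$ and $W(s,\Gamma(s))<0$ for $0\leq s\leq t$. Suppose that at $s=0$ there are no radii $0<r<r'\leq\Gamma(s)$ with $W(s,r)<0<W(s,r')$. Then there are none at $s=t$.
\end{lem}

\begin{proof}
Otherwise, for some $\ell>0$ there is a first time $s>0$ at which $W(s,r)\leq-\ell$ and $W(s,r')\geq\ell$ for some $r<r'\leq\Gamma(s)$. Let $r''\in(r,r')$ be a zero of $W(s,\cdot)$. We may assume that $r$ minimizes $W(s,\cdot)$ on $[0,r'']$, and that $r'$ maximizes it on $[r'',\Gamma(s)]$. Both are interior points. The equation then gives $\partial_tW(s,r)>0$ and $\partial_tW(s,r')<0$. So both inequalities hold slightly before time $s$, which is a contradiction.
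\end{proof}

\end{document}
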